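\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[subsection]{Example}

\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cI{\mathcal I}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cT{\mathcal T}
\newcommand\bbC{\mathbb C}
\newcommand\bbM{\mathbb M}
\newcommand\bbN{\mathbb N}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[The reduction property in products of matrix algebras]{The reduction property and reductive algebras in products of matrix algebras}
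\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Clou\^atre and Marcoux proved that a weak-$*$ closed subalgebra of a product of matrix algebras is similar to a $C^*$-algebra if, in every one of its representations, invariant subspaces have invariant complements. We show that a single representation is enough, namely the standard one. The defining representation is enough if and only if the matrix sizes are bounded. When they are unbounded, we construct a weakly closed, unital, non-self-adjoint subalgebra all of whose invariant subspaces are reducing. Thus the reductive algebra problem has a negative answer among block diagonal algebras with finite blocks.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cH$ be a complex Hilbert space. An algebra $\cA\subset B(\cH)$ has the \emph{reduction property} if each of its closed invariant subspaces is the range of an idempotent in the commutant $\cA'$. Every algebra similar to a $C^*$-algebra has this property, and one would like to know when the converse holds.

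Gifford \cite{Gif} approached the converse through two stronger conditions. The \emph{complete reduction property} is the reduction property for the infinite ampliation of $\cA$. The \emph{total reduction property}, which amenable algebras have, is the reduction property for the image of $\cA$ under every bounded representation on a Hilbert space. Gifford conjectured that a weak-$*$ closed algebra with the complete reduction property is similar to a $C^*$-algebra, and proved this for algebras containing enough compact operators. Marcoux and Popov \cite{MP} obtained the same conclusion for norm closed abelian algebras with the total reduction property. Choi, Farah and Ozawa \cite{CFO} showed that it fails for a certain norm closed amenable subalgebra of $\prod_n\bbM_2$. Our starting point is the theorem of Clou\^atre and Marcoux \cite[Theorem 1.1]{CM} that a weak-$*$ closed subalgebra of
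\[
\cM_k=\prod_{\lambda\in\Lambda}\bbM_{k(\lambda)}
\]
with the total reduction property is similar to a $C^*$-algebra.

Less is known about the reduction property alone, which was studied by Fong \cite{Fong} and Rosenoer \cite{Ros82,Ros93}. The extreme case is that of a \emph{reductive} algebra, meaning one whose invariant subspaces have invariant orthogonal complements. It is the subject of a classical problem \cite[Chapter 9]{RR}.

\bigskip
\noindent\textbf{The reductive algebra problem.} Must a unital reductive algebra that is closed in the weak operator topology be self-adjoint?
\bigskip

The answer is affirmative for commutative algebras of normal operators, by Sarason \cite{Sar}. It is also affirmative when the von Neumann algebra generated by the reducing projections has a cyclic vector, by Hoover \cite{Hoo}. Loebl and Muhly \cite{LM} showed that it is negative if one only asks for closure in the weak-$*$ topology. This paper concerns the following question, which involves both circles of ideas.

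\bigskip
\noindent\textbf{Question.} Let $\cA\subset\cM_k$ be a weak-$*$ closed subalgebra that has the reduction property in one faithful normal representation of $\cM_k$. Is $\cA$ similar to a $C^*$-algebra?
\bigskip

Such a representation is determined by cardinals $m(\lambda)\geq1$, and acts on
\[
\cH_{k,m}=\bigoplus_{\lambda}\bbC^{k(\lambda)}\otimes\ell^2(m(\lambda)).
\]
The \emph{defining} representation has $m=1$, and the \emph{standard} one has $m=k$. We answer the question for both.

Section \ref{S:pre} fixes terminology. In Section \ref{S:red} we prove a dimension-free similarity estimate for algebras of matrices. From it we deduce that, in any of these representations, an algebra with the reduction property is similar to a reductive one. Section \ref{S:pos} passes from reductive to self-adjoint algebras and contains our first main result.

\begin{thm}\label{T:A}
Let $\cA\subset\cM_k$ be a weak-$*$ closed subalgebra. Assume either that $m(\lambda)\geq k(\lambda)$ for all $\lambda$, or that $k$ is bounded. Then $\cA$ has the reduction property on $\cH_{k,m}$ if and only if $X\cA X^{-1}$ is a $C^*$-algebra for some invertible $X\in\cM_k$.
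\end{thm}

The case $m=k$ contains the theorem of Clou\^atre and Marcoux. In Section \ref{S:neg} we show that the choice of representation matters.

\begin{thm}\label{T:B}
Assume that $\inf_\lambda m(\lambda)/k(\lambda)=0$. Then there is a unital subalgebra of $\cM_k$ that is reductive on $\cH_{k,m}$, closed in the weak operator topology of $B(\cH_{k,m})$, and not isomorphic to any $C^*$-algebra.
\end{thm}

For the defining representation, the answer to our question is therefore affirmative exactly when $k$ is bounded (Corollary \ref{C:dich}). Theorem \ref{T:B} also answers the reductive algebra problem in the negative. A proper weakly closed transitive algebra would do so as well, but no such algebra lies in a product of matrix algebras, and we know of no earlier block diagonal example.

\section{Preliminaries and background material}\label{S:pre}

\subsection{Modules}
Algebras are not assumed to be unital or closed unless we say so. Given $\cA\subset B(\cH)$, a \emph{submodule} is a closed invariant subspace. For a submodule $V$ we put
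\[
\kappa(V)=\inf\{\|e\|:e\in\cA',\ e^2=e,\ e\cH=V\}.
\]
A non-zero submodule is \emph{irreducible} if it has no proper non-zero submodule. This includes a one-dimensional submodule on which $\cA$ acts as zero. Applying a similarity is the same as passing to an equivalent inner product, and we use the two descriptions interchangeably.

We need three standard facts about finite-dimensional modules. First, if every submodule is complemented, then the module is a direct sum of irreducible ones. Second, a module map between irreducible modules is zero or invertible, and the endomorphisms of an irreducible module are scalar (Schur's lemma). Third, if $V_1,\ldots,V_n$ are pairwise non-isomorphic irreducible modules with non-zero action, then $\cA$ maps onto $\bigoplus_iB(V_i)$ (the Burnside--Wedderburn theorem). We also use the identity $\|1-e\|=\|e\|$ for Hilbert space idempotents $e\neq0,1$.

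\subsection{Products of matrix algebras}
Products consist of bounded families, and $\tr$ is the unnormalized trace. The weak-$*$ continuous functionals on $\cM_k$ are those of the form $\psi(a)=\sum_\lambda\tr(\psi_\lambda a_\lambda)$ with $\sum_\lambda\|\psi_\lambda\|_1<\infty$. The following familiar averaging argument shows that being similar to a $C^*$-algebra does not depend on $m$.

\begin{lem}\label{L:unit}
Let $\cA\subset\cM_k$ be the range of a bounded homomorphism $\theta$ defined on a $C^*$-algebra. Then $X\cA X^{-1}$ is a $C^*$-algebra for some invertible $X\in\cM_k$.
\end{lem}

\begin{proof}
Adjoin an identity to the domain, extend $\theta$ unitally, and let $C$ be the norm of the extension. The $\lambda$-th coordinates of the images of the unitaries form a group of matrices bounded by $C$. Its closure $G_\lambda$ is a compact group. Put $X_\lambda=(\int_{G_\lambda}g^*g\,dg)^{1/2}$, so that $C^{-1}\leq X_\lambda\leq C$. With $X=(X_\lambda)_\lambda$, the map $X\theta(\cdot)X^{-1}$ sends unitaries to unitaries. Hence it is a $*$-homomorphism.
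\end{proof}

\section{A reduction to reductive algebras}\label{S:red}

We begin in finite dimensions. Gifford \cite[Lemma 4.3.11]{Gif} and Clou\^atre and Marcoux \cite[Theorem 2.8]{CM} bound the similarity using projections in further representations of the algebra. The next estimate uses the given representation only. As in \cite{Fong,Gif,MP}, the information comes from complementing graph subspaces.

\begin{thm}\label{T:fd}
Let $\cH$ be finite-dimensional, let $\cA\subset B(\cH)$ be an algebra, and let $K\geq1$ satisfy $\kappa(V)\leq K$ for every submodule $V$. Then $\cH$ has a Hilbert norm $\|\cdot\|'$ for which $\cA$ is self-adjoint and
\[
(264K^4)^{-1}\|\xi\|\leq\|\xi\|'\leq264K^4\|\xi\|,\qquad\xi\in\cH.
\]
\end{thm}

\begin{proof}
As a module, $\cH=\bigoplus_iV_i\otimes F_i$ with the $V_i$ irreducible and pairwise non-isomorphic. Thus $\cB=\cA'$ equals $\bigoplus_i1\otimes\operatorname{End}(F_i)$. Choose non-zero vectors $v_i\in V_i$ and give $v_i\otimes F_i$ the inner product inherited from $\cH$. Restriction to these subspaces is a contractive isomorphism of $\cB$ onto $\bigoplus_iB(v_i\otimes F_i)$. This makes $\cB$ a $C^*$-algebra, whose norm $|\cdot|$ satisfies $|b|\leq\|b\|$. Projections and unitaries of $\cB$ will refer to this structure. We estimate
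\[
C=\max\{\|b\|:b\in\cB,\ |b|\leq1\}.
\]

Let $n\in\cB$ with $n^2=0$ and $|n|=1$. Choose an idempotent $f\in\cB$ with range $\ker n$ and $\|f\|\leq K$, and put $e=1-f$. Then $\|e\|\leq K$, $fn=ne=n$ and $en=0$. For $t>0$, the element $e+tn$ is idempotent. Let $g\in\cB$ be an idempotent with the same range and $\|g\|\leq K$. The relation $(e+tn)g=g$ gives $fg=tng$. Multiplying $g(e+tn)=e+tn$ on the left by $f$, we obtain
\[
tn=fge+t^2ngn.
\]
Hence $t\|n\|\leq K^3+t^2C|ngn|\leq K^3+t^2CK$. Taking $t=K/\sqrt C$, we conclude that
\[
\|n\|\leq M|n|\quad\text{whenever }n^2=0,\qquad\text{where }M=2K^2\sqrt C.
\]

Now let $x\in\cB$ with $|x|\leq1$. If $p$ is a projection, then $[p,x]=px(1-p)-(1-p)xp$ is a difference of two elements of square zero, so $\|[2p-1,x]\|\leq4M$. The real and imaginary parts of a unitary $u$ are convex combinations of elements $2p-1$, so $\|[u,x]\|\leq8M$. Replacing $x$ by $xu^{-1}$ gives $\|uxu^{-1}-x\|\leq8M$. Averaging over the unitary group of $\cB$, we find a central element $z$ with $|z|\leq1$ and $\|z-x\|\leq8M$.

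A central projection $p$ is the only idempotent in $\cB$ with range $p\cH$. So $\|2p-1\|\leq\|p\|+\|1-p\|\leq2K$, and it follows that $\|z\|\leq4K$. Altogether,
\[
C\leq4K+16K^2\sqrt C\leq4K+128K^4+C/2,
\]
and therefore $C\leq264K^4$.

Define $\|\xi\|'=(\int\|u\xi\|^2\,du)^{1/2}$, integrating over the unitary group of $\cB$. This norm satisfies the stated bounds and makes $\cB$ self-adjoint. By the Burnside--Wedderburn theorem, $\cA$ is an ideal of the $C^*$-algebra $\cB'$, so it is self-adjoint too.
\end{proof}

The definition of the reduction property gives no uniform bound on the idempotents. We recover one by a gliding hump argument, modelled on that of Davis, Dean and Singer \cite{DDS} for Banach spaces.

For the rest of this section, we assume that $\cA\subset B(\cH)$ has the reduction property and that \emph{the finite-dimensional submodules span a dense subspace of $\cH$}. The latter holds for all subalgebras of $\cM_k$ on $\cH_{k,m}$, and for the triangular algebras of \cite{CM}. Applying idempotents from $\cA'$, we see that every submodule is then the closed span of its finite-dimensional submodules.

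\begin{lem}\label{L:hump}
There are a submodule $\cH_0$ of finite codimension and a constant $K$ such that $\kappa(V)\leq K$ for every finite-dimensional submodule $V\subset\cH_0$.
\end{lem}

\begin{proof}
Let $\cF$ be the family of submodules of finite codimension. It is closed under finite intersections. Moreover $\bigcap\cF=\{0\}$, since a finite-dimensional submodule has a complement in $\cF$. So the orthogonal projections onto the members of $\cF$ decrease strongly to $0$. Consequently, for each finite-dimensional subspace $U$ there is $Y\in\cF$ with
\begin{equation}\label{E:angle}
\|u\|\leq2\|u+y\|,\qquad u\in U,\ y\in Y.
\end{equation}

Suppose that the lemma fails, and put $Y_0=\cH$. Recursively, choose a finite-dimensional submodule $V_n\subset Y_{n-1}$ with $\kappa(V_n)>n$, and then $Y_n\subset Y_{n-1}$ in $\cF$ satisfying \eqref{E:angle} for $U=V_1+\cdots+V_n$. Every finite sum $v=\sum_iv_i$ with $v_i\in V_i$ then satisfies $\|v_n\|\leq4\|v\|$. So $v\mapsto v_n$ extends to a module projection of $V=\overline{\sum_iV_i}$ onto $V_n$, of norm at most $4$. This gives $n<\kappa(V_n)\leq4\kappa(V)$ for all $n$, which is impossible.
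\end{proof}

\begin{thm}\label{T:str}
For a suitable equivalent inner product, there is an orthogonal decomposition
\begin{equation}\label{E:dec}
\cH=\bigoplus_iV_i\otimes E_i,
\end{equation}
in which the $V_i$ are pairwise non-isomorphic finite-dimensional irreducible modules, the $E_i$ are non-zero Hilbert spaces, and $\cA$ acts on the first factors. For this inner product, $\cA'=\prod_i1\otimes B(E_i)$ and $\cA$ is reductive.
\end{thm}

\begin{proof}
Take $\cH_0$ from Lemma \ref{L:hump}. By Theorem \ref{T:fd}, each finite-dimensional submodule $U\subset\cH_0$ has an inner product $\langle\cdot,\cdot\rangle_U$ making $\cA|_U$ self-adjoint. These inner products are uniformly equivalent to the original one. Their limit along a cofinal ultrafilter on the directed set of all such $U$ extends to an equivalent inner product on $\cH_0$, which we use from now on.

Let $V\subset W\subset\cH_0$ be finite-dimensional submodules. For every $U\supset W$, the projection of $W$ onto $V$ that is orthogonal for $\langle\cdot,\cdot\rangle_U$ is a module map. Since $W$ is finite-dimensional, this persists in the limit. As $W$ is arbitrary, $V$ reduces $\cA|_{\cH_0}$.

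By Zorn's lemma, $\cH_0$ is now an orthogonal sum of finite-dimensional irreducible submodules. Let $T$ be a module isomorphism between two distinct summands. Its graph reduces $\cA|_{\cH_0}$, so $T^*$ is a module map and $T^*T$ is scalar. Thus isomorphic summands are unitarily equivalent.

An invariant complement of $\cH_0$ is a finite direct sum of irreducible submodules. Declare these to be orthogonal to each other and to $\cH_0$. Renorm them one at a time so that isomorphic summands remain unitarily equivalent. Grouping the summands gives \eqref{E:dec}, and Schur's lemma identifies $\cA'$. Finally, each submodule is the range of an element of the von Neumann algebra $\cA'$, so its orthogonal projection lies in $\cA'$.
\end{proof}

In particular, $\cA''$ is similar to a von Neumann algebra and has the same invariant subspaces as $\cA$. So if $\cA$ is reflexive, it is itself similar to a von Neumann algebra. The next two sections examine what happens without reflexivity.

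\section{Weak-$*$ closed algebras with the reduction property}\label{S:pos}

We keep the setting and the inner product of Theorem \ref{T:str}. Let $I$ be the set of indices for which $\cA$ has non-zero action on $V_i$, and put $\cN=\prod_{i\in I}B(V_i)$. We let $\cN$ act on \eqref{E:dec} in the natural way, and as zero on the remaining summand if there is one. Then $\cA\subset\cN$, and $\cA$ maps onto every finite subproduct of $\cN$. The following observation is essentially in \cite{Sar,Hoo}.

\begin{lem}\label{L:rank}
Let $\psi$ be a weak-$*$ continuous functional on $\cN$ that annihilates $\cA$. If $\rank\psi_i\leq\dim E_i$ for all $i\in I$, then $\psi=0$.
\end{lem}

\begin{proof}
Singular value decompositions of the $\psi_i$ give $\xi,\xi'\in\cH$ with $\psi(b)=\langle b\xi,\xi'\rangle$ for $b\in\cN$. The orthogonal projection $P$ onto $\overline{\cA\xi}$ lies in $\cA'=\cN'$, and $P\xi'=0$. The vector $(1-P)\xi$ is annihilated by $\cA$, hence by $\cN$. Thus $\psi(b)=\langle Pb\xi,\xi'\rangle=0$.
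\end{proof}

For blocks of bounded size, we shall produce an annihilating functional of rank at most one in every block. This rests on a commutative lemma, whose proof repeatedly moves mass off finite sets in the manner of Brown, Shields and Zeller \cite{BSZ}.

\begin{lem}\label{L:sweep}
Let $Y$ be a set partitioned into classes with at most $d$ elements each, and let $\cC\subset\ell^\infty(Y)$ be a unital algebra that separates points. Suppose that $\mu\in\ell^1(Y)$ annihilates $\cC$ and that $\mu(y_0)\neq0$. Then $\cC$ is annihilated by some $\nu\in\ell^1(Y)$ with $\nu(y_0)=1$ whose support meets each class at most once.
\end{lem}

\begin{proof}
We may assume that $Y$ is the support of $\mu$. Write $\rho\equiv\rho'$ if $\rho-\rho'$ annihilates $\cC$, and put $\eps=1/(2d)$.

Let $y\in Y$ and let $F\subset Y$ be a finite set containing $y$. Choose $g\in\cC$ equal to $1$ at $y$ and to $0$ on the rest of $F$. Then
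\[
f(y)=-\mu(y)^{-1}\sum_{x\notin F}\mu(x)g(x)f(x),\qquad f\in\cC.
\]
The right-hand side defines a weak-$*$ continuous functional on $\ell^\infty(Y\setminus F)$. It is multiplicative on $\cC|_{Y\setminus F}$, hence on the weak-$*$ closure of this algebra, where it therefore has norm at most $1$. By duality, $\delta_y\equiv\rho$ for some $\rho\in\ell^1(Y\setminus F)$ with $\|\rho\|_1\leq1+\eps$. Summing over $y$ gives the following statement:

\smallskip
\noindent$(*)$ for every $\rho\in\ell^1(Y)$ and every finite set $F$, there is $\rho'\equiv\rho$ that vanishes on $F$ and satisfies $\|\rho'\|_1\leq(1+\eps)\|\rho\|_1$.
\smallskip

Let $F_0$ be the class of $y_0$, and choose $\rho_0\equiv-\delta_{y_0}$ vanishing on $F_0$. Suppose that $\rho_n$ vanishes on a finite union of classes $F_n$. By selecting a point of largest mass in sufficiently many classes, we find a finite set $Z_n\subset Y\setminus F_n$ that meets each class at most once and satisfies $\|\rho_n1_{Z_n}\|_1\geq\eps\|\rho_n\|_1$. Let $F_{n+1}$ be the union of $F_n$ and the classes meeting $Z_n$. By $(*)$, there is $\rho_{n+1}\equiv\rho_n-\rho_n1_{Z_n}$ that vanishes on $F_{n+1}$ and satisfies
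\[
\|\rho_{n+1}\|_1\leq(1-\eps^2)\|\rho_n\|_1.
\]
Then $\nu=\delta_{y_0}+\sum_n\rho_n1_{Z_n}$ has the required properties.
\end{proof}

To reach a commutative algebra we use Razmyslov's observation that alternating polynomials absorb traces; see \cite[Section 1.4]{Row}.

\begin{prop}\label{P:pi}
Let $\cA\subset\prod_{i\in I}\bbM_{d(i)}$ be an algebra that maps onto every finite subproduct, where $\sup_id(i)<\infty$. If $\cA$ is not weak-$*$ dense, then it is annihilated by a non-zero weak-$*$ continuous functional $\varphi$ with $\rank\varphi_i\leq1$ for all $i$.
\end{prop}

\begin{proof}
Let $\psi\neq0$ be weak-$*$ continuous and annihilate $\cA$. Discarding the other coordinates, we may assume that $\psi_i\neq0$ for all $i$. Put $d=\max_id(i)$, $N=d^2$ and $I_0=\{i:d(i)=d\}$, and fix $i_0\in I_0$. Let $\cT\subset\ell^\infty(I_0)$ be the unital algebra generated by the functions $i\mapsto\tr(a_i)$ with $a\in\cA$. It separates the points of $I_0$.

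Let $\cI\subset\cA$ be the span of the values on $\cA$ of the Capelli polynomial
\[
c(x;y)=\sum_{\pi\in S_N}\operatorname{sgn}(\pi)\,y_0x_{\pi(1)}y_1\cdots x_{\pi(N)}y_N.
\]
This polynomial is multilinear and alternating in $x_1,\ldots,x_N$, so the elements of $\cI$ vanish off $I_0$. On the $N$-dimensional space $\bbM_d$, left multiplication by $a$ has trace $d\tr(a)$. Hence, on $\bbM_d$,
\[
\sum_{s=1}^Nc(x_1,\ldots,ax_s,\ldots,x_N;y)=d\tr(a)\,c(x;y).
\]
It follows that $\cT\cI\subset\cI$.

Every matrix unit $e_{pq}$ is a value of $c$ on $\bbM_d$. Indeed, let $x_s=e_{p_sq_s}$ enumerate the matrix units, and take $y_0=e_{pp_1}$, $y_s=e_{q_sp_{s+1}}$ for $0<s<N$, and $y_N=e_{q_Nq}$. So there is $h\in\cI$ such that $\mu(i)=\tr(\psi_ih_i)$ is non-zero at $i_0$. The element $\mu\in\ell^1(I_0)$ annihilates $\cT$, because $\sum_i\mu(i)t(i)=\psi(th)=0$ for $t\in\cT$.

Choose $a\in\cA$ such that $a_{i_0}$ has $d$ distinct eigenvalues, and let $z_0$ be one of them. Put
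\[
Y=\{(i,z):i\in I_0,\ z\text{ is an eigenvalue of }a_i\},
\]
partitioned according to the first coordinate. Let $\cC\subset\ell^\infty(Y)$ be the span of the functions $t(i)z^s$ with $t\in\cT$ and $s\geq0$. This is a unital algebra that separates points. Let $\hat\mu(i,z)$ be $\mu(i)$ times the algebraic multiplicity of $z$. Then
\[
\sum_{(i,z)\in Y}\hat\mu(i,z)t(i)z^s=\sum_{i\in I_0}\mu(i)t(i)\tr(a_i^s)=0.
\]
Apply Lemma \ref{L:sweep} to $\hat\mu$ at $(i_0,z_0)$ to obtain $\nu$. Define
\[
\varphi_i=\sum_z\nu(i,z)\adj(z-a_i)\quad(i\in I_0),\qquad\varphi_i=0\quad(i\notin I_0),
\]
where $\adj$ is the adjugate.

Each of these sums has at most one non-zero term, and the adjugate of a singular matrix has rank at most one. The adjugates are uniformly bounded, so $\sum_i\|\varphi_i\|_1<\infty$. Also $\varphi_{i_0}\neq0$, since $z_0$ is a simple eigenvalue. By the Cayley--Hamilton theorem and Newton's identities, $\adj(z-a_i)$ is a polynomial in $z$, $a_i$ and the traces of the powers of $a_i$, with coefficients independent of $i$. Hence, for $b\in\cA$, the function $(i,z)\mapsto\tr(\adj(z-a_i)b_i)$ lies in $\cC$, and so $\varphi(b)=0$.
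\end{proof}

\begin{proof}[Proof of Theorem \ref{T:A}]
An algebra similar to a $C^*$-algebra has the reduction property. Conversely, assume that $\cA$ has the reduction property on $\cH_{k,m}$, and apply Theorem \ref{T:str}. Each $V_i$ admits a non-zero module map into some $\bbC^{k(\lambda)}$, and this map is injective. For such a $\lambda$ we have $\dim V_i\leq k(\lambda)$. Moreover $\dim E_i\geq m(\lambda)$, because $\cH_{k,m}$ contains $m(\lambda)$ copies of $\bbC^{k(\lambda)}$.

If $m\geq k$, then every weak-$*$ continuous functional on $\cN$ meets the rank condition of Lemma \ref{L:rank}, so $\cA$ is weak-$*$ dense in $\cN$. If $k$ is bounded, the same conclusion follows from Proposition \ref{P:pi} and Lemma \ref{L:rank}. Since $\cA$ is weak-$*$ closed, $\cA=\cN$. Now apply Lemma \ref{L:unit}.
\end{proof}

The preprint \cite{OAI} proves that every bounded unital homomorphism from a unital $C^*$-algebra into $B(\cH)$ is similar to a $*$-homomorphism. Combined with Theorem \ref{T:A}, it shows that a weak-$*$ closed subalgebra of $\cM_k$ with the reduction property in the standard representation has the total reduction property, and that all of its bounded representations are completely bounded. We do not use \cite{OAI} elsewhere.

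\section{Reductive algebras that are not self-adjoint}\label{S:neg}

We construct the algebra of Theorem \ref{T:B} one block at a time. At each stage an auxiliary representation records the blocks already used, and the next lemma adds one more. Part (i) will yield a linear relation between the blocks. Part (iii) lets an element be small on a few prescribed vectors of the new block. The price is a large norm in that block, but it is not passed on to the auxiliary representation. Part (ii) lets us stop doing this at any stage and keep the element bounded.

\begin{lem}\label{L:step}
For each $\delta>0$ there is $n(\delta)\in\bbN$ with the following property. Let $m\in\bbN$, $r=m+1$ and $\eps>0$. Let $D$ and $G$ be finite-dimensional Hilbert spaces with $\dim G\geq n(\delta)\,r\dim D$. Then there are a finite-dimensional Hilbert space $D'$, a unital homomorphism $\nu:B(D)\oplus B(G)\to B(D')$, and operators
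\[
\alpha:D\to G\otimes\bbC^r,\quad\beta:G\otimes\bbC^r\to D,\quad u:D\to D',\quad v:D'\to D,
\]
with $\|\alpha\|\leq1$, $\|\beta\|\leq2$, $\|u\|\leq1$ and $\|v\|\leq1/4$, such that the following hold for every $x\in B(D)$.
\begin{enumerate}
\item[\rm(i)] $x=\beta(g\otimes1)\alpha+v\,\nu(x,g)\,u$ for all $g\in B(G)$.
\item[\rm(ii)] There is $g\in B(G)$ with $\|g\|\leq\|x\|$ and $\|\nu(x,g)\|\leq\|x\|$.
\item[\rm(iii)] For each subspace $Y\subset G$ with $\dim Y\leq m$, there is $g\in B(G)$ with $\|g|_Y\|\leq\eps\|x\|$ and $\|\nu(x,g)\|\leq(1+2\delta)\|x\|$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $S\geq2$ with $\sum_{s>S}(1+\delta)^{-2s}\leq1/16$, and put $n(\delta)=S+1$.

\emph{A scalar model.} On $F=\bbC^{S+2}$, define
\begin{align*}
Z(a,c_0,\ldots,c_S)&=(a,\,0,\,c_0,\ldots,c_{S-2},\,c_0+\cdots+c_{S-1}),\\
\ell(a,c_0,\ldots,c_S)&=a-c_0-c_S.
\end{align*}
Denote the coordinate vectors by $f,f_0,\ldots,f_S$ and put $\omega=f+f_0$. Then
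\[
Z^s\omega=f+f_s+f_S\quad(0<s<S),\qquad Z^S\omega=f+f_S,\qquad Z^s\omega=f\quad(s>S).
\]
The vectors $Z^s\omega$, $s\geq0$, span $F$. Also $\ell(Z^s\omega)$ equals $0$ for $s\leq S$ and $1$ for $s>S$. Give $F$ the Hilbert norm for which
\[
\ell^2\to F,\qquad(\gamma_s)_{s\geq0}\mapsto\sum_s\gamma_s(1+\delta)^{-s}Z^s\omega
\]
is a quotient map. Then
\begin{equation}\label{E:model}
\|\omega\|\leq1,\qquad\|Z\|\leq1+\delta,\qquad\|\ell\|\leq1/4.
\end{equation}

\emph{The maps.} Put $E=D\otimes\bbC^r$ and write $G=E^{S+1}\oplus G_0$ as an orthogonal sum, with the copies of $E$ indexed by $0,\ldots,S$. Operators on $D$ or $E$ act on tensor products through the first factor. Define an isometry
\[
J:D\to E\otimes\bbC^r,\qquad Ja=r^{-1/2}\sum_{i=1}^ra\otimes e_i\otimes e_i.
\]
Write the vectors of $G\otimes\bbC^r$ as $\zeta=(\zeta_0,\ldots,\zeta_S,\zeta')$, and put
\[
\alpha a=(Ja,0,\ldots,0),\qquad\beta\zeta=J^*\zeta_0+J^*\zeta_S.
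\]
As a vector space, let $D'=D\oplus(G\otimes\bbC^r)$, and define
\[
\nu(x,g)=x\oplus(g\otimes1),\qquad ua=(a,\alpha a),\qquad v(a,\zeta)=a-\beta\zeta.
\]
Property (i) and the bounds on $\alpha$ and $\beta$ are immediate.

\emph{The norm of $D'$.} Given $(a,\zeta)\in D'$, write
\[
\zeta_s=\eps^s(Jc_s+w_s)\quad(s<S),\qquad\zeta_S=Jc_S+w_S,
\]
with $c_s\in D$ and $w_s\perp JD$. For a constant $L\geq1$ to be chosen below, set
\begin{equation}\label{E:norm}
\|(a,\zeta)\|^2=\|(a,c_0,\ldots,c_S)\|_{D\otimes F}^2+L^2\sum_{s<S}\|w_s\|^2+L^{-2}\|w_S\|^2+\|\zeta'\|^2.
\end{equation}
This expresses $D'$ as an orthogonal sum of four spaces. In these coordinates $ua=a\otimes\omega$, while $v$ is $1\otimes\ell$ on the first summand and zero on the others. So \eqref{E:model} gives the bounds on $u$ and $v$.

For (ii), take $g_x=x\oplus\cdots\oplus x\oplus0$. Each of the first three summands in \eqref{E:norm} is the tensor product of $D$ with a Hilbert space, and $\nu(x,g_x)$ acts on it as $x\otimes1$. On the fourth summand it is zero. This proves (ii).

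\emph{Proof of} (iii). Define $T:G\to E$ by $T(\xi_0,\ldots,\xi_S,\xi')=\sum_{s<S}\eps^{-s}\xi_s$. Let $P\in B(E)$ be the orthogonal projection onto $TY$. The positive operator $J^*PJ\in B(D)$ has trace $\tr(P)/r\leq m/r$. Therefore $Q=J^*(1-P)J\geq1/r$. The operator $\Gamma=Q^{-1}(1-P)\in B(E)$ satisfies
\[
\Gamma TY=\{0\},\qquad J^*\Gamma J=1,\qquad\|\Gamma\|\leq r.
\]
Define $h\in B(G)$ by
\[
h\xi=(0,\,\eps\xi_0,\ldots,\eps\xi_{S-2},\,\Gamma T\xi,\,0),\qquad\xi=(\xi_0,\ldots,\xi_S,\xi').
\]
Then $\|h|_Y\|\leq\eps$.

We now compute $\nu(1,h)$ in the coordinates of \eqref{E:norm}. It fixes $a$ and annihilates $\zeta'$. It replaces $(c_0,w_0)$ by $0$, and $(c_s,w_s)$ by $(c_{s-1},w_{s-1})$ for $0<s<S$. Since $J^*\Gamma J=1$, the new values of $c_S$ and $w_S$ are, respectively,
\[
\sum_{s<S}c_s+J^*\Gamma\sum_{s<S}w_s\qquad\text{and}\qquad(1-JJ^*)\Gamma\sum_{s<S}(Jc_s+w_s).
\]
So the diagonal blocks of $\nu(1,h)$ are $1\otimes Z$, a truncated shift, $0$ and $0$. Each has norm at most $1+\delta$.

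There are three other blocks: from the second summand to the first, from the first to the third, and from the second to the third. Their norms are at most $C/L$, $C/L$ and $C/L^2$. Here $C$ is independent of $L$, and also of $Y$ because $\|\Gamma\|\leq r$. Choosing $L\geq3C/\delta$, we get $\|\nu(1,h)\|\leq1+2\delta$ for every $Y$. Finally, $g=g_xh$ satisfies (iii), since $\nu(x,g)=\nu(x,g_x)\nu(1,h)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:B}]
\emph{The algebra.} We choose distinct indices $\lambda_j$, finite-dimensional Hilbert spaces $D_j$, and unital homomorphisms $\sigma_j:\cM_k\to B(D_j)$ depending only on the coordinates $\lambda_0,\ldots,\lambda_j$. Start with any $\lambda_0$, and put $D_0=\bbC^{k(\lambda_0)}$, $\sigma_0(y)=y_{\lambda_0}$ and $\eps_0=1$.

Let $j\geq1$. Since $\inf m/k=0$, there is a new index $\lambda_j$ with $m(\lambda_j)$ finite and
\[
k(\lambda_j)\geq n(2^{-j})\,r_j\dim D_{j-1},\qquad\text{where }r_j=m(\lambda_j)+1.
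\]
Choose $0<\eps_j\leq\eps_{j-1}$ with $\eps_j\|\sigma_{j-1}\|\leq1/j$. Apply Lemma \ref{L:step} with $\delta=2^{-j}$, $m=m(\lambda_j)$, $\eps=\eps_j$, $D=D_{j-1}$ and $G=\bbC^{k(\lambda_j)}$. Call the resulting objects $D_j,\nu_j,\alpha_j,\beta_j,u_j,v_j$, and put
\[
\sigma_j(y)=\nu_j(\sigma_{j-1}(y),y_{\lambda_j}).
\]
The set
\[
\cA_0=\{y\in\cM_k:\sup_j\|\sigma_j(y)\|<\infty\}
\]
is a unital algebra. Let $\cA\subset\cM_k$ be its closure in the weak operator topology of $B(\cH_{k,m})$.

\emph{The algebra is proper.} Iterating (i), we have for every $y\in\cM_k$ and $N\geq1$
\[
y_{\lambda_0}=\sum_{j=1}^Nv_1\cdots v_{j-1}\beta_j(y_{\lambda_j}\otimes1)\alpha_ju_{j-1}\cdots u_1+v_1\cdots v_N\sigma_N(y)u_N\cdots u_1.
\]
If $y\in\cA_0$, the last term tends to $0$. Fix a unit vector $a\in D_0$ and put
\[
\xi_j=2^{-j}\alpha_ju_{j-1}\cdots u_1a,\qquad\xi_j'=2^j(v_1\cdots v_{j-1}\beta_j)^*a.
\]
These vectors lie in $\bbC^{k(\lambda_j)}\otimes\bbC^{r_j}$ and satisfy $\|\xi_j\|\leq2^{-j}$ and $\|\xi_j'\|\leq2^{3-j}$. The functional
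\[
\varphi(y)=\langle y_{\lambda_0}a,a\rangle-\sum_{j\geq1}\langle(y_{\lambda_j}\otimes1)\xi_j,\xi_j'\rangle
\]
vanishes on $\cA_0$. Since $r_j\leq2m(\lambda_j)$, it is a sum of two vector functionals on $\cH_{k,m}$. It is thus continuous in the weak operator topology, and so it vanishes on $\cA$. But it takes the value $1$ at the identity of the block $\lambda_0$. Hence $\cA\neq\cM_k$.

\emph{The algebra is reductive.} Let $\zeta\in\cH_{k,m}$, and let $b\in\cM_k$ be a contraction with only finitely many non-zero coordinates. We claim that $b\zeta\in\overline{\cA_0\zeta}$.

For $i\geq1$, let $Y_i\subset\bbC^{k(\lambda_i)}$ be the span of the $m(\lambda_i)$ components of $\zeta_{\lambda_i}$. Take $j$ so large that $b_{\lambda_i}=0$ for $i>j$, and let $N>j$. Put $y_\lambda=b_\lambda$ for $\lambda\notin\{\lambda_i:i>j\}$. Choose the remaining coordinates $y_{\lambda_i}$ successively, with $x=\sigma_{i-1}(y)$: use (iii) with $Y=Y_i$ when $j<i\leq N$, and use (ii) when $i>N$. Since $\prod_{i\geq1}(1+2^{1-i})<8$, we have
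\[
\|\sigma_i(y)\|\leq8\|\sigma_j\|\quad(i\geq j),\qquad\|y_{\lambda_i}\|\leq8\|\sigma_j\|\quad(i>N).
\]
So $y$ is bounded and belongs to $\cA_0$. Furthermore,
\[
\|y\zeta-b\zeta\|\leq8\|\sigma_j\|\,\eps_{j+1}\|\zeta\|+8\|\sigma_j\|\Big(\sum_{i>N}\|\zeta_{\lambda_i}\|^2\Big)^{1/2}.
\]
Letting $N\to\infty$ shows that $b\zeta$ is within $8\|\zeta\|/(j+1)$ of $\overline{\cA_0\zeta}$. Letting $j\to\infty$ proves the claim.

The finitely supported elements are strongly dense in $\cM_k$. It follows that $\cA$ and $\cM_k$ have the same invariant subspaces, and in particular that $\cA$ is reductive.

Suppose, finally, that $\cA$ were isomorphic as a Banach algebra to a $C^*$-algebra. By Lemma \ref{L:unit} it would be similar to a von Neumann algebra, hence reflexive. This would force $\cA=\cM_k$, which we have excluded.
\end{proof}

Theorems \ref{T:A} and \ref{T:B} together settle the defining representation.

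\begin{cor}\label{C:dich}
Let $\cM_k$ act on $\bigoplus_\lambda\bbC^{k(\lambda)}$. The following statements are equivalent.
\begin{enumerate}
\item[\rm(i)] The function $k$ is bounded.
\item[\rm(ii)] Every weak-$*$ closed subalgebra of $\cM_k$ with the reduction property is similar to a $C^*$-algebra.
\item[\rm(iii)] Every weakly closed unital reductive subalgebra of $\cM_k$ is self-adjoint.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{T:A} shows that (i) implies (ii). Under (ii), an algebra as in (iii) is similar to a von Neumann algebra and hence reflexive, and a reflexive reductive algebra is self-adjoint. Theorem \ref{T:B} with $m=1$ shows that (iii) implies (i).
\end{proof}

For weak-$*$ closed algebras, even all the finite ampliations of the defining representation together do not suffice.

\begin{eg}
Let $k$ be unbounded, and carry out the construction above with $m(\lambda)=\lceil k(\lambda)^{1/2}\rceil$. The resulting algebra $\cA$ is weak-$*$ closed and is not isomorphic to a $C^*$-algebra. Since $\dim D_j\to\infty$, we have $m(\lambda_j)\to\infty$. The proof of reductivity only required $\dim Y_i\leq m(\lambda_i)$ for large $i$, so it applies to vectors in any finite multiple of $\bigoplus_\lambda\bbC^{k(\lambda)}$. Thus every finite ampliation of the defining representation of $\cA$ is reductive.
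\end{eg}

We have not determined the answer for all multiplicities. For instance, we do not know it when $k$ is unbounded and $m=\lceil k/2\rceil$. Nor does Theorem \ref{T:B} contradict Gifford's conjecture: by Theorem \ref{T:A}, the algebras constructed here do not have the complete reduction property.

\end{document}
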